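\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,text={16.5cm,25.2cm},centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{Volume-preserving flows with small orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ulam asked whether a self-map of a manifold has a fixed point when all its orbits are small enough. The classical counterexamples are flows which trap open sets. We give smooth volume-preserving counterexamples on $\R^n$ for every $n\geq 3$. More generally, a nonsingular volume-preserving flow in dimension at least three can be deformed, within its flux class, to flows with arbitrarily small orbits if and only if this class is zero. We also prove that every closed hypersurface of $\R^4$ is a $C^0$-limit of hypersurfaces with arbitrarily small characteristics.
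\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a manifold with an open cover $\mathcal U$. A vector field on $M$ is \emph{nonsingular} if it has no zeros. We call its orbits \emph{$\mathcal U$-small} if each of them is contained in a member of $\mathcal U$.

In Problem 110 of the Scottish Book \cite{Mau81}, Ulam asks whether a continuous self-map of a manifold has a fixed point as soon as all its iterates are close enough to the identity. In dimension at least three the answer is no. Wilson's plugs \cite{Wil66} turn any nonsingular flow into one with small orbits, and K.~Kuperberg and C.~Reed \cite{KR81} answered Ulam with such a flow on $\R^3$. There are also examples without closed orbits \cite{KR89}, even real analytic ones \cite{KK96}. All these constructions shorten orbits by trapping open sets of points, which is impossible in the presence of an invariant volume. This leaves the following question, which to our knowledge goes back to G.~Kuperberg:

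\begin{ques}\label{ques:main}
Is there a volume-preserving flow on $\R^3$ without fixed points whose orbits have uniformly bounded diameter?
\end{ques}

The closest result we know of is due to J.~Ford \cite{For17}. Adapting the nested solid tori of Jones and Yorke \cite{JY69}, he obtains measure-preserving flows without fixed points in which each orbit is bounded, with no uniform bound. The volume-preserving form of the related Seifert conjecture has been disproved, in class $C^1$ by G.~Kuperberg \cite{Kup96} and recently in class $C^\infty$ \cite{HS26}. For that problem it is enough to break a few closed orbits, whereas here all orbits have to be shortened.

We answer Question \ref{ques:main} affirmatively:

\begin{thm}\label{thm:euclid}
For every $n\geq3$ and $\eps>0$ there is a nonsingular, divergence-free, $\Z^n$-periodic $C^\infty$ vector field on $\R^n$ all of whose orbits have diameter less than $\eps$. For small $t>0$, its time-$t$ map $f$ is a volume-preserving diffeomorphism without fixed points, and $|f^k(x)-x|<\eps$ for all $x\in\R^n$ and $k\in\Z$.
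\end{thm}

The Poincar\'e--Bendixson theorem excludes $n=2$. On an arbitrary manifold with a volume form $\mu$, a volume-preserving vector field $X$ has a \emph{flux class} $[\iota_X\mu]\in H^{n-1}(M;\R)$. This class turns out to be the only obstruction:

\begin{thm}\label{thm:main}
Let $X$ be a smooth nonsingular volume-preserving vector field on a manifold $(M,\mu)$ of dimension $n\geq3$, compact or not. The following are equivalent:
\begin{enumerate}
\item The flux class of $X$ is zero.
\item For every open cover $\mathcal U$, there is a path of smooth nonsingular volume-preserving vector fields with constant flux class from $X$ to a vector field with $\mathcal U$-small orbits.
\end{enumerate}
\end{thm}

\begin{coro}\label{coro:all}
For every open cover $\mathcal U$, each homotopy class of nonsingular vector fields on $(M,\mu)$ contains a volume-preserving field with $\mathcal U$-small orbits. In particular, such fields exist on every oriented $3$-manifold.
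\end{coro}

In dimension three the construction can be carried out on an energy level of a Hamiltonian system. Recall that the \emph{characteristics} of a hypersurface $M$ in a symplectic manifold $(W,\Omega)$ are the leaves of $\ker(\Omega|_M)$.

\begin{thm}\label{thm:ham}
Let $M$ be a closed orientable hypersurface of a symplectic $4$-manifold $(W,\Omega)$ such that $\Omega|_M$ is exact, and fix a Riemannian metric on $W$. For every $\eps>0$ there is a smooth embedding of $M$, isotopic to the inclusion and $\eps$-close to it in the $C^0$ distance, such that all characteristics of its image have diameter less than $\eps$.
\end{thm}

For instance, there is a smooth proper Hamiltonian on $\R^4$ with a regular level $C^0$-close to the unit sphere on which every orbit has diameter less than $\eps$.

The strategy resembles J.~Lema's construction of codimension one foliations whose leaves lift to bounded sets \cite[Sections 3 and 4]{Lem21}. He confines the leaves in bounded saturated regions, and he obtains these regions by turbulizing along transverse unknots. We use a conservative analogue of turbulization, in which a flow is opened along a transverse circle and the gap is filled with closed orbits. Along a small unknot this creates a solid torus carrying any prescribed flux. Along two crossing circles it allows us to permute three bundles of orbits. We divide $M$ into small regions and use the first operation to make the flux from one region to another equal to the flux in the opposite direction. The second operation then sends each bundle of orbits back to the region it was leaving.

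Our turbulization is a variant of G.~Kuperberg's Dehn-twisted plug \cite{Kup96}, and like it relies on Wilson's cancellation between two copies of a plug. Embedding plugs in a symplectic neighborhood, as we do for Theorem \ref{thm:ham}, is an idea from the work on the Hamiltonian Seifert conjecture (see \cite{Gin95,Cie97}).

\section{Preliminaries}

\subsection{Flux}
Manifolds, embeddings, forms and vector fields are of class $C^\infty$. Throughout, $M$ is a manifold without boundary of dimension $n\geq3$ with a volume form $\mu$, and $m=n-2$. An \emph{orbit} is a maximal integral curve, and we do not assume completeness.

A vector field $X$ is volume-preserving when $\omega_X=\iota_X\mu$ is closed. We call $X$ \emph{exact} when $\omega_X$ is exact. A \emph{section} is an embedded hypersurface transverse to $X$, not necessarily closed in $M$. The form $\omega_X$ restricts to a volume form $\nu$ on each section, which orients it and is invariant under holonomy. The $\nu$-measure of a subset is its \emph{flux}.

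A property holds for \emph{almost every orbit} if the exceptional orbits fill a $\mu$-null set. By Fubini's theorem, the orbits through a $\nu$-null subset of a section fill a $\mu$-null set, and an invariant $\mu$-null set meets every section in a $\nu$-null set.

The next result (see \cite[Section 2.4.3]{Gro86} or \cite[Section 20.4]{EM02}) is needed only for Corollary \ref{coro:all}.

\begin{thm}[Gromov]\label{thm:gromov}
Every nonsingular vector field on $(M,\mu)$ is homotopic, through nonsingular vector fields, to an exact one.
\end{thm}

\subsection{Bricks and rings}
A \emph{brick} is an embedded closed cube of dimension $n-1$ in a section. Slicing a brick along its first coordinate, we can divide it into bricks with any prescribed positive fluxes having the right sum. A \emph{ring} is an embedded copy of $S^1\times[0,1]^m$ in a section. Its \emph{segments} are the bricks $I\times[0,1]^m$, where $I\subset S^1$ is a closed arc.

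A \emph{manifold with faces} is a manifold with corners in which each corner point of codimension $k$ belongs to $k$ distinct faces. We use the smooth triangulation theorem of Cairns and Whitehead in the following form (see \cite[Chapter 7]{Ver84}; it also follows from \cite{Ill78} by doubling along the faces).

\begin{thm}\label{thm:triang}
A compact manifold with faces is a finite union of smoothly embedded simplices of top dimension with disjoint interiors.
\end{thm}

In a simplex with barycentric coordinates $\lambda_i$, the set where a given $\lambda_i$ is the largest is a cube, with coordinates $\lambda_k/\lambda_i$ for $k\neq i$. Hence a compact submanifold with faces of codimension zero in a section is a finite union of bricks with disjoint interiors.

Rings have a normal form, given by Knothe's triangular map \cite{Kno57}:

\begin{lemma}\label{lemma:ring}
Near a ring $R$ in a section there are coordinates $(\theta,y)\in\R/L\Z\times\R^m$ in which $\nu=d\theta\wedge dy$ and $R=\R/L\Z\times[0,1]^m$, where $dy=dy_1\wedge\dots\wedge dy_m$. In these coordinates the segments of $R$ are still the sets $I\times[0,1]^m$.
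\begin{proof}
Write $\nu=f\,dx_0\wedge\dots\wedge dx_m$ near $S^1\times[0,1]^m$, reversing $x_0\in S^1$ if necessary so that $f>0$. Let $f_i(x_0,\dots,x_i)$ be the integral of $f$ over $(x_{i+1},\dots,x_m)\in[0,1]^{m-i}$, with $f_m=f$. Put
$$L=\int_{S^1}f_0\,dx_0,\qquad \theta=\int_0^{x_0}f_0\,dx_0,\qquad y_i=\frac1{f_{i-1}}\int_0^{x_i}f_i\,dx_i .$$
This map is triangular. Its diagonal derivatives are positive and their product is $f$. Finally, $\theta$ depends only on $x_0$, and $y_i$ goes from $0$ to $1$ when $x_i$ does.
\end{proof}
\end{lemma}

\subsection{Plugs}
Contrary to custom, we do not ask the ends of a plug to match.

\begin{defn}
Let $(\Sigma,\nu)$ be a section. A \emph{plug} of length $\ell$ over $\Sigma$ is a nonsingular vector field $P$ on $\Sigma\times\R$ which preserves $dt\wedge\nu$, satisfies $dt(P)\geq0$, and equals $\partial_t$ outside a compact subset of $\Sigma\times(0,\ell)$. A measure-preserving bijection $g$ of $\Sigma$ is a \emph{transition map} of $P$ if, for almost every $x$, the orbit of $(x,0)$ passes through $(g(x),\ell)$.
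\end{defn}

Transition maps may be discontinuous. Placing one plug after another composes their transition maps.

Suppose that $\Sigma$ is a relatively compact open subset of a larger section. Flowing it for a short time in both directions gives a flow box. We identify this box with $\Sigma\times[0,\ell]$ so that the section is the middle level, $X=c\,\partial_t$ and $\mu=c^{-1}dt\wedge\nu$ for a constant $c>0$. To \emph{insert} $P$ is to replace $X$ by $cP$ in the box. The resulting field $X'$ is nonsingular and volume-preserving. Since $dt(P)\geq0$, so is every convex combination of $X$ and $X'$. The same holds if we insert plugs in a locally finite family of boxes with disjoint closures.

\section{Some remarks}

We will only have to keep track of almost every orbit:

\begin{lemma}\label{lemma:ae}
If almost every orbit of a vector field on a Riemannian manifold has diameter at most $r$, then every orbit does.
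\begin{proof}
If $\varphi_t$ is the local flow, the inequality $d(x,\varphi_t(x))\leq r$ holds on a dense subset of the domain of $\varphi_t$. By continuity it holds on the whole domain.
\end{proof}
\end{lemma}

\begin{rem}
The points which enter a plug and never leave it form a null set, because the plug has finite volume. So if the ends of the plug match, its transition map is the identity, and almost every orbit is unchanged outside the box. This is why Wilson's method does not apply to Question \ref{ques:main}.
\end{rem}

The obstruction in Theorem \ref{thm:main} is the asymptotic cycle of Schwartzman \cite{Sch57}:

\begin{lemma}\label{lemma:necessary}
Let $B_1,B_2,\ldots$ be embedded closed $n$-balls in $M$. If every orbit of a volume-preserving field $Y$ is contained in some $B_k$, then $Y$ is exact.
\begin{proof}
The flow $\varphi_t$ of $Y$ is complete. Let $M_k$ be the set of points whose orbit is contained in $B_k$ but in no earlier ball. These sets form a partition of $M$ into invariant Borel sets. Let $\beta$ be a closed $1$-form with compact support, and write $\beta=dh$ near $B_k$. Then
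$$\int_{M_k}\beta(Y)\,\mu=\frac{d}{dt}\Big|_{t=0}\int_{M_k}(h\circ\varphi_t)\,\mu=0 .$$
Summing over $k$ gives $\int_M\beta\wedge\omega_Y=0$. By Poincar\'e duality, $\omega_Y$ is exact.
\end{proof}
\end{lemma}

Open covers can be traded for metrics:

\begin{lemma}\label{lemma:metric}
For every open cover $\mathcal U$ there is a complete Riemannian metric on $M$ such that each set of diameter at most $1$ lies in a member of $\mathcal U$.
\begin{proof}
Take a complete metric $g_0$, and let $r(x)$ be the supremum of the radii $r\leq1$ for which $B(x,r)$ lies in a member of $\mathcal U$. The function $r$ is positive and $1$-Lipschitz. Choose a smooth $f\geq6/r$. On $B(x,r(x)/2)$ we have $f\geq4/r(x)$, so a path from $x$ which leaves this ball has length at least $2$ in the complete metric $f^2g_0$.
\end{proof}
\end{lemma}

\section{Constructions}\label{section:constructions}

All our plugs will be built from a single model. We first open a gap around the boundary of a cube in $\R^m$, allowing the vector field to vanish. We then multiply by a circle and remove the zeros by spinning along it.

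\begin{cons}[Turbulization]\label{cons:turb}
Fix $L,\Lambda>0$, $\alpha\in\R$ and $0<\delta<1/6$, and let $V=(-3\delta,1+3\delta)^m$. We define a vector field $P$ on $\R/L\Z\times V\times\R$, with coordinates $(\theta,y,t)$.

Choose smooth functions of one variable as follows.
\begin{itemize}
\item The function $\rho$ is the identity outside $(-2\delta,1+2\delta)$. It equals $0$ on $[-\delta,\delta]$ and $1$ on $[1-\delta,1+\delta]$, and $\rho'>0$ outside these two intervals.
\item The function $\chi$ takes values in $[0,1]$, equals $1$ on $[-2\delta,1+2\delta]$, and is supported in $(-3\delta,1+3\delta)$.
\item The function $\sigma$ takes values in $[0,1]$, equals $1$ on $[1,2]$, is supported in $(0,3)\cup(3,6)$, and satisfies $\sigma(t+3)=\sigma(t)$ for $t\in[0,3]$.
\end{itemize}
Let $p_{i,t}:V\to V$ be the map which changes only the $i$-th coordinate, replacing it by
\begin{equation}\label{eq:collapse}
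y_i+\sigma(t)\,\big(\rho(y_i)-y_i\big)\prod_{k\neq i}\chi(y_k).
\end{equation}
Put $\pi(y,t)=p_{1,t}\circ\dots\circ p_{m,t}(y)$, and let $J(y,t)$ be the Jacobian of $\pi$ with respect to $y$. Since \eqref{eq:collapse} is nondecreasing in $y_i$, we have $J\geq0$. Define a vector field $Z$ on $V\times\R$ by
$$\iota_Z(dt\wedge dy)=\pi^*dy .$$
Then $Z$ is divergence-free, $d\pi(Z)=0$ and $dt(Z)=J$. Moreover, $Z=\partial_t$ outside a compact subset of $V\times(0,6)$, and $Z=J\partial_t$ for $t\in[1,2]$.

Let $a(y,t)$ be a smooth function with compact support in $V\times(0,3)$ which equals $\Lambda$ on the compact set $\{J=0,\ 0\leq t\leq3\}$. Let $u(y)$ be a smooth function equal to $1$ on $[\delta,1-\delta]^m$ and supported in $[-\delta,1+\delta]^m$. Let $v(t)$ be a smooth function of integral $1$ supported in $(1,2)$. We set
\begin{equation}\label{eq:plug}
P=Z+A\,\partial_\theta,\qquad A(y,t)=a(y,t)-a(y,t-3)+\alpha\,v(t)\,u(y)\,J(y,t).
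\end{equation}
\end{cons}

A \emph{reservoir} is an embedded copy of $S^1\times[0,1]^{n-1}$ on which the vector field is a positive constant multiple of $\partial_\theta$. Its flux is that of any of its \emph{cross-sections}, the bricks $\{\theta\}\times[0,1]^{n-1}$. It plays the role of the Reeb component created by the usual turbulization.

\begin{lemma}\label{lemma:turb}
The field $P$ is a plug of length $6$ over $(\R/L\Z\times V,d\theta\wedge dy)$. Its transition map is $(\theta,y)\mapsto(\theta+\alpha,y)$ for $y\in[0,1]^m$, and the identity elsewhere. It has a reservoir of flux $\Lambda(2\delta)^m$.
\begin{proof}
The field $P$ is divergence-free because $Z$ is and $A$ does not depend on $\theta$. We have $dt(P)=J\geq0$, and $A=\pm\Lambda$ wherever $J=0$. Thus $P$ is a plug.

For $t\in[1,2]$, each $p_{i,t}$ preserves both the cube $[-2\delta,1+2\delta]^m$ and its complement, and on this cube
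\begin{equation}\label{eq:middle}
\pi(y,t)=(\rho(y_1),\dots,\rho(y_m)).
\end{equation}
Hence $P=\Lambda\partial_\theta$ on $\R/L\Z\times[-\delta,\delta]^m\times[1,2]$, which is the reservoir.

Now let $y\in V$ have no coordinate equal to $0$ or $1$. As a function of its $i$-th variable, \eqref{eq:collapse} is either a diffeomorphism or the function $\rho$. In both cases a value other than $0$ and $1$ has exactly one preimage, and the derivative is positive there. Inverting the maps $p_{i,t}$ one at a time, we see that $\pi^{-1}(y)$ is a smooth graph $\{(z(t),t)\}$ along which $J>0$. It satisfies $z(0)=z(6)=y$, and $z(t+3)=z(t)$ for $t\in[0,3]$.

This graph is an orbit of $Z$. So the $P$-orbit of $(\theta,y,0)$ reaches $(\theta',y,6)$, where
$$\theta'-\theta=\int_0^6\frac{A(z(t),t)}{J(z(t),t)}\,dt=\alpha\,u(z(1)).$$
Indeed, the two terms containing $a$ cancel, and $z$ is constant on $[1,2]$. By \eqref{eq:middle}, $z(1)\in(\delta,1-\delta)^m$ if $y\in(0,1)^m$, and $z(1)\notin[-\delta,1+\delta]^m$ otherwise. Therefore $u(z(1))$ is $1$ in the first case and $0$ in the second.
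\end{proof}
\end{lemma}

\begin{coro}\label{coro:plugs}
Let $\Sigma$ be a nonempty section.
\begin{enumerate}
\item For every $w>0$ there is a plug over $\Sigma$ whose transition map is the identity and which has a reservoir of flux $w$.
\item Let $Q$ and $B$ be segments of equal flux of a ring $R\subset\Sigma$. There is a bijection $f$ of $\Sigma$, equal to the identity outside $R$, such that $f(Q)=B$ and both $f$ and $f^{-1}$ are transition maps of plugs.
\end{enumerate}
\begin{proof}
Use Construction \ref{cons:turb} in the coordinates of Lemma \ref{lemma:ring}, with $\delta$ small, and extend it by $\partial_t$. For (1), take a ring around a small circle in $\Sigma$, which exists because $\dim\Sigma\geq2$. Then put $\alpha=0$ and adjust $\Lambda$. For (2), the arcs defining $Q$ and $B$ have the same length, so they differ by a rotation of some angle $\alpha$. Use the angles $\alpha$ and $-\alpha$.
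\end{proof}
\end{coro}

The map $f$ moves a whole ring, whereas we want to move only some given bricks. We fix this with a classical fact: the commutator of two permutations whose supports share a single point is a $3$-cycle.

\begin{defn}
Let $Q,B,B'$ be disjoint bricks. Parametrize them by $[-1,1]^{n-1}$, preserving orientation, and extend the parametrizations slightly. A \emph{pair of tracks} consists of two embedded oriented circles $\gamma_1,\gamma_2$ in $M$, nowhere tangent to the vector field, such that:
\begin{enumerate}
\item $\gamma_1$ runs positively along the first axis of $Q$ and the first axis of $B$, and $\gamma_2$ along the second axis of $Q$ and the first axis of $B'$, all axes being slightly prolonged.
\item The circles meet the three bricks nowhere else, and meet each other only at the center of $Q$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lemma:switch}
Let $Q,B,B'$ be disjoint bricks of equal flux with a pair of tracks, and let $C$ be the union of the bricks and the tracks. Every neighborhood of $C$ contains a section $\Sigma\supset C$ with a plug whose transition map sends $Q$ onto $B$, $B$ onto $B'$ and $B'$ onto $Q$, and is the identity elsewhere.
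\begin{proof}
At a point of $\gamma_i$, the hyperplanes containing the tangent to $\gamma_i$ and transverse to the vector field form a nonempty affine space. So along the four arcs of the tracks outside the bricks we can choose a field of such hyperplanes, tangent to the extended bricks near the endpoints. Thicken the arcs to thin strips tangent to these hyperplanes, which lie in the extended bricks near their ends. Together with the extended bricks, they form an immersed hypersurface. Near $C$ it is embedded and transverse to the vector field, and this gives $\Sigma$.

The section $\Sigma$ is oriented, the parametrizations are positive, and $GL^+_m(\R)$ is connected. Hence $\gamma_1$ has a trivialized tubular neighborhood in $\Sigma$ which agrees with the coordinates of $Q$ and $B$ along their axes. We obtain an embedding into $\Sigma$ of a neighborhood of
$$(S^1\times\{0\})\cup\big((I\cup I')\times[-1,1]^m\big)\subset S^1\times\R^m,$$
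which is the extended parametrization of $Q$ near $I\times[-1,1]^m$ and that of $B$ near $I'\times[-1,1]^m$. Choose a smooth function $r:S^1\to(0,1]$ equal to $1$ on $I\cup I'$ and very small outside a small neighborhood of $I\cup I'$. The image of $\{(\theta,y):\max_i|y_i|\leq r(\theta)\}$ is a ring $R_1$ having $Q$ and $B$ as segments. Using the positive coordinates $(x_2,-x_1,x_3,\dots)$ on $Q$, we get in the same way a ring $R_2$ along $\gamma_2$ having $Q$ and $B'$ as segments.

These rings can be taken as close as we like to $Q\cup\gamma_1\cup B$ and $Q\cup\gamma_2\cup B'$, so that they meet only near $Q$. There $R_1$ is contained in $\{|x_i|\leq1 \text{ for all } i\neq1\}$, and $R_2$ in $\{|x_i|\leq1\text{ for all }i\neq2\}$. Thus $R_1\cap R_2=Q$.

Corollary \ref{coro:plugs} gives maps $f$ and $g$, supported in $R_1$ and $R_2$, with $f(Q)=B$ and $g(Q)=B'$. Let $\tau$ be the involution equal to $f$ on $Q$, to $f^{-1}$ on $B$ and to the identity elsewhere. Since $f=\tau$ on $R_2$, we have $fgf^{-1}=\tau g\tau$, and so
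$$fgf^{-1}g^{-1}=\tau\circ(g\tau g^{-1}).$$
The involution $g\tau g^{-1}$ exchanges $g(Q)=B'$ with $g(B)=B$ and fixes all other points. Hence the commutator permutes the bricks as required. It is the transition map of four plugs placed one after another.
\end{proof}
\end{lemma}

\section{Proof of Theorem \ref{thm:main}}\label{section:proof}

Fix a nonsingular exact vector field $X$ with local flow $\varphi_t$, a complete Riemannian metric on $M$, and $\eps>0$. We start by describing the flow in terms of bricks.

\begin{lemma}\label{lemma:disks}
There is a locally finite family of disjoint closed $(n-1)$-disks $D_j$, transverse to $X$ and of diameter at most $\eps/2$, with the following properties.
\begin{enumerate}
\item Every point of $M$ is interior to an orbit arc of diameter at most $\eps/2$ with both endpoints in $D=\bigcup_jD_j$.
\item Let $T:D\to D$ be the first return map and $E_{jl}=D_j\cap T^{-1}(D_l)$. Then $E_{jj}$ is empty. The closure of $E_{jl}$ is a finite union of bricks with disjoint interiors, and differs from $E_{jl}$ by a null set.
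\end{enumerate}
\begin{proof}
Write $\mathbb D_r$ for the closed ball of radius $r$ in $\R^{n-1}$. Take a locally finite family of flow boxes $F_k\cong\mathbb D_2\times[-2,2]$ of diameter at most $\eps/2$, whose vertical segments are orbit arcs and whose inner parts $\mathbb D_1\times[-1,1]$ cover $M$.

We choose finitely many disks in each box, by induction on $k$. For $y\in\mathbb D_1$, the segment $\{y\}\times(1,2)$ meets the disks already chosen in a finite set. Pick a point of the segment outside this set. Every horizontal disk of $F_k$ contained in a small enough neighborhood of this point misses the earlier disks, and meets each vertical segment of each box at most once. By compactness, finitely many such disks have concentric open disks of half the radius whose projections cover $\mathbb D_1$. Perturbing their heights makes them disjoint. We do the same in $\mathbb D_2\times(-2,-1)$.

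Call the resulting disks $\widehat D_j$, and let $r_j:\widehat D_j\to[0,1]$ be the square of the normalized radial coordinate. We take $D_j=\{r_j\leq c_j\}$ with $c_j\in(1/2,1)$. Then (1) holds, and $E_{jj}$ is empty.

Given $j$ and distinct indices $j_1,\dots,j_p$, consider the set of $(x,t_1,\dots,t_p)$ such that $x\in\operatorname{int}\widehat D_j$ and $\varphi_{t_i}(x)\in\operatorname{int}\widehat D_{j_i}$ for all $i$. It is a manifold on which $x$ is a local coordinate. By the theorems of Sard and Fubini, we can choose the numbers $c_j$ so that, in each of these countably many cases, $(c_{j_i})_i$ is a regular value of $(r_{j_i}(\varphi_{t_i}(x)))_i$.

Let $x\in D_j$. Follow its orbit until it first meets the interior of a disk at a positive time, and let $D_j=D_{j_0},D_{j_1},\dots,D_{j_p}$ be the disks met, in order. This arc lies in a vertical segment of a box, so the indices are distinct. Let $f_i$ be the pullback of $r_{j_i}-c_{j_i}$ by holonomy to a neighborhood of $x$ in $\widehat D_j$. Near $x$, the set $E_{jl}$ is empty unless $l=j_i$ for some $i\geq1$, in which case it is
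$$\{f_0\leq0,\ f_1>0,\ \dots,\ f_{i-1}>0,\ f_i\leq0\}.$$
Those of the functions $f_0,\dots,f_p$ which vanish at $x$ have independent differentials there. Hence $\overline{E_{jl}}$ is a compact manifold with corners, and it differs from $E_{jl}$ by a null set. The faces through a corner come from distinct disks, so Theorem \ref{thm:triang} applies.
\end{proof}
\end{lemma}

The map $T$ is a bijection of $D$ preserving $\nu$. Let $U_j$ be the open $\eps$-neighborhood of $D_j$. These sets are connected, relatively compact and of diameter at most $5\eps/2$, and they form a locally finite cover of $M$. The intersection $U_j\cap U_l$ contains $\overline{E_{jl}}$, as well as the orbit arc from $x$ to $T(x)$ for every $x\in E_{jl}$.

We record the fluxes as a possibly infinite real $1$-chain in the nerve of this cover:
$$\zeta=\sum_{j,l}\nu(E_{jl})\,[j,l],\qquad\text{where }[l,j]=-[j,l].$$
The next lemma is the only step of the construction which uses exactness.

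\begin{lemma}\label{lemma:balance}
There is a family of oriented triangles $[a,b,c]$ of the nerve, with weights $w_{abc}>0$, such that
$$\zeta+\sum w_{abc}\big([a,b]+[b,c]+[c,a]\big)=0 .$$
\begin{proof}
It is enough to show that $\langle\xi,\zeta\rangle=0$ for every finitely supported $1$-cocycle $\xi$. Indeed, the functional $\xi\mapsto-\langle\xi,\zeta\rangle$ on finitely supported $1$-cochains then factors through the coboundary map. An extension of the resulting functional to all finitely supported $2$-cochains is a possibly infinite $2$-chain with boundary $-\zeta$. We orient its triangles so that the nonzero coefficients are positive.

Let $\{\lambda_k\}$ be a partition of unity subordinate to $\{U_k\}$. On $U_j$ define $h_j=\sum_k\xi(j,k)\lambda_k$, where $\xi(j,j)=0$. The cocycle condition gives $h_j-h_l=\xi(j,l)$ on $U_j\cap U_l$. So the forms $dh_j$ fit together into a closed $1$-form $\beta$ with compact support. Let $h:D\to\R$ be equal to $h_j$ on $D_j$. For $x\in E_{jl}$, the integral of $\beta$ along the orbit from $x$ to $T(x)$ is
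$$h_j(T(x))-h_j(x)=h(T(x))-h(x)+\xi(j,l).$$
These arcs, without their final points, partition $M$. Therefore
$$\int_M\beta\wedge\omega_X=\int_M\beta(X)\,\mu=\int_D(h\circ T-h)\,\nu+\langle\xi,\zeta\rangle=\langle\xi,\zeta\rangle .$$
The left side vanishes by Stokes' theorem, because $\omega_X$ is exact.
\end{proof}
\end{lemma}

From now on we think of the indices as colors.

\begin{defn}
A \emph{coloring} for a nonsingular volume-preserving field consists of a locally finite family of bricks, each labelled by an ordered pair of indices, and a function $\kappa$ assigning an index to each point outside the bricks, such that:
\begin{enumerate}
\item $\kappa^{-1}(j)\subset U_j$, and each brick labelled $(j,l)$ lies in $U_j\cap U_l$.
\item Along almost every orbit, $\kappa$ is locally constant outside the bricks. It equals $j$ just before and $l$ just after each crossing of a brick labelled $(j,l)$.
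\end{enumerate}
\end{defn}

\begin{lemma}\label{lemma:triples}
By inserting plugs in $X$ we can obtain an exact field $X_1$ which has a coloring with the following property. Its bricks are pairwise disjoint, and they are partitioned into triples $(Q,B,B')$ of bricks of equal flux, with labels of the form $(j,j)$, $(l,j)$, $(j,l)$ respectively.
\begin{proof}
For $x\notin D$, let $\kappa(x)$ be the index of the first disk met by the forward orbit of $x$. Label the bricks forming $\overline{E_{jl}}$ by $(j,l)$. This is a coloring for $X$. For almost every $x$ the first disk is met in its interior, and then $\kappa$ is constant near $x$.

For each triangle $[a,b,c]$ of Lemma \ref{lemma:balance}, choose a small closed ball in $(U_a\cap U_b\cap U_c)\setminus D$ on which $\kappa$ is constant. These balls form a locally finite family, and we take them disjoint. In the interior of each, insert the plug of Corollary \ref{coro:plugs}(1), with a reservoir of flux $w_{abc}$. The resulting field $X_1$ is exact, since $H^{n-1}_c(\R^n)=0$.

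Take three cross-sections of the reservoir and label them $(a,b)$, $(b,c)$, $(c,a)$ in the order of the flow. Give the colors $b$, $c$, $a$ to the parts of the reservoir which follow them. The rest of the ball keeps its color. Since the reservoir is invariant, this is a coloring for $X_1$.

For $j\neq l$ there are finitely many bricks labelled $(j,l)$ or $(l,j)$. By Lemma \ref{lemma:balance}, the two labels carry the same total flux. Two finite partitions of an interval have a common refinement, so after slicing the bricks we can group them in pairs $(B,B')$ of equal flux, labelled $(l,j)$ and $(j,l)$.

It remains to separate the bricks. The disks $D_j$ and the chosen cross-sections form a locally finite family of disjoint compact transversals, and each is tiled by finitely many bricks. Give these transversals disjoint flow collars. In each collar, push the bricks forward by distinct positive times, and color the region swept by a brick with the first index of its label. If the times are small, the region swept by a brick labelled $(j,l)$ stays in $U_j\cap U_l$. Almost every orbit avoids the boundaries of the bricks, so we still have a coloring, and its bricks are now disjoint.

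Finally, for each pair $(B,B')$ add a copy $Q$ of $B'$ inside the region swept by $B'$, at a time different from those of all other bricks of that collar. Label it $(j,j)$.
\end{proof}
\end{lemma}

\begin{prop}\label{prop:small}
By inserting plugs in $X_1$, in boxes of diameter less than $9\eps$, we can obtain a field $Y$ all of whose orbits have diameter at most $21\eps$.
\begin{proof}
We first choose tracks for the triples, one triple at a time. The bricks of a triple lie in one of the connected open sets $U_j$, so their prolonged axes can be joined by paths in $U_j$ to form two loops. A brick has arbitrarily small neighborhoods which it does not disconnect. Hence we can reroute the paths around every brick they meet, staying within distance $3\eps$ of $U_j$. Since $n\geq3$, a small generic perturbation makes the paths embedded, nowhere tangent to $X_1$, and disjoint from each other and from the earlier tracks.

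The sets $C$ of Lemma \ref{lemma:switch} associated with the triples are then compact, disjoint and of diameter less than $9\eps$. They form a locally finite family, because the bricks do and the metric is complete. So we can choose sections $\Sigma\supset C$ as in that lemma, and flow boxes $\Sigma\times[0,\ell]$ of diameter less than $9\eps$ which have disjoint closures and meet only their own three bricks. Insert the plugs of Lemma \ref{lemma:switch} in these boxes, and call the result $Y$.

Consider one box, with transition map $g$. We claim that
\begin{equation}\label{eq:color}
\kappa(g(x),\ell)=\kappa(x,0)\quad\text{for almost every }x\in\Sigma.
\end{equation}
If $x$ is outside the three bricks, then $g(x)=x$ and the $X_1$-orbit $\{x\}\times[0,\ell]$ crosses no brick. Otherwise, the entry color is the first index of the label of the brick containing $x$, and the exit color is the second index of the label of the brick containing $g(x)$. The labels of $Q,B,B'$ are $(j,j),(l,j),(j,l)$. Thus both colors are $j$ for $Q\to B$, both are $l$ for $B\to B'$, and both are $j$ for $B'\to Q$. This proves \eqref{eq:color}.

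An orbit of $Y$ can enter a box only through its bottom and leave only through its top. The exceptional orbits of the coloring meet these sections in null sets. Therefore almost every orbit of $Y$ has the following two properties. First, each of its arcs outside the boxes is part of a non-exceptional orbit of $X_1$ and crosses no brick, so it has a single color. Second, each of its passages through a box satisfies \eqref{eq:color}.

A compact orbit arc makes finitely many passages. So such an orbit either stays in one box, or has the same color $j$ at all its points outside the boxes. In the latter case it stays within distance $9\eps$ of $U_j$. Its diameter is at most $21\eps$ in both cases, and Lemma \ref{lemma:ae} extends this bound to all orbits.
\end{proof}
\end{prop}

We can now prove Theorem \ref{thm:main}. The implication (2)$\Rightarrow$(1) is Lemma \ref{lemma:necessary}, applied to a cover by the interiors of countably many closed balls. For the converse, we may refine $\mathcal U$ to a cover of this kind. Take the metric of Lemma \ref{lemma:metric} and $\eps=1/21$. The field $Y$ of Proposition \ref{prop:small} has $\mathcal U$-small orbits, so it is exact by Lemma \ref{lemma:necessary}. The straight segments from $X$ to $X_1$ and from $X_1$ to $Y$ consist of nonsingular exact fields. This completes the proof. Corollary \ref{coro:all} follows by Theorem \ref{thm:gromov}.

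To obtain Theorem \ref{thm:euclid}, consider on $\R^n/\Z^n$ the field
$$X=\cos(2\pi x_3)\,\partial_{x_1}+\sin(2\pi x_3)\,\partial_{x_2}.$$
It is nonsingular and divergence-free, and it is exact because it has mean zero. Apply Theorem \ref{thm:main} to a cover by balls of radius less than $\min(\eps/2,1/4)$, and lift the resulting field to $\R^n$. Each orbit lies in a single lift of a ball. The periods of a nonsingular flow on a compact manifold are bounded away from zero, so the time-$t$ map has no fixed points for small $t>0$.

\section{Proof of Theorem \ref{thm:ham}}

In this section $n=3$, so $y$ is a single variable. Give $\Sigma\times\R^2$ the symplectic form $\nu+ds\wedge dt$. We call a plug $P$ of length $\ell$ over $\Sigma$ \emph{$\eta$-thin} if there is an embedding
$$e:\Sigma\times\R\to\Sigma\times\R\times(-\eta,\eta)\qquad\text{with}\qquad e^*(\nu+ds\wedge dt)=\iota_P(dt\wedge\nu),$$
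which is isotopic to $(x,t)\mapsto(x,t,0)$ through embeddings preserving $t$, by an isotopy with compact support in $\Sigma\times(0,\ell)$. Placing $\eta$-thin plugs one after another gives an $\eta$-thin plug.

\begin{lemma}\label{lemma:thin}
For every $\eta>0$, the plugs of Corollary \ref{coro:plugs} can be taken $\eta$-thin and of length $12$, provided that in (1) we allow finitely many disjoint reservoirs of total flux $w$.
\begin{proof}
We first arrange that $\int A(y,t)\,dy=0$ for every $t$ in Construction \ref{cons:turb}. Changing $a$ in the region $y\in(1+2\delta,1+3\delta)$, where $J=1$, we may assume that $\int a(y,t)\,dy=0$. By \eqref{eq:middle}, we have $\int uJ\,dy=1$ for $t\in[1,2]$. So it is enough to subtract $\alpha v(t)u_0(y)$ from $A$, where $u_0$ has integral $1$ and is supported in $(-\delta,\delta)$. The orbits used to compute the transition map avoid the support of this term. The field remains nonsingular if $\Lambda>\max|\alpha vu_0|$, which is no restriction when $\alpha=0$.

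Now $S(y,t)=\int_{-3\delta}^yA(r,t)\,dr$ has compact support in $V\times(0,6)$. Define
$$e(\theta,y,t)=\big(\theta,\pi(y,t),t,S(y,t)\big).$$
Since $Z=\pi_y\partial_t-\pi_t\partial_y$, we have
$$e^*(d\theta\wedge dy+ds\wedge dt)=d\theta\wedge d\pi+A\,dy\wedge dt=\iota_P(dt\wedge d\theta\wedge dy).$$
For fixed $t$, the function $\pi$ is nondecreasing in $y$, and $S_y=A\neq0$ wherever $\pi_y=0$. Hence $y\mapsto(\pi,S)$ is an injective immersion, and $e$ is an embedding. The linear interpolation between $e$ and the standard inclusion is an isotopy, because at intermediate times its second component has positive $y$-derivative.

To make the plug thin, we slice the ring. Given $N$ and $0\leq k<N$, transport $P$ by the map $y\mapsto(y+k)/N$, which multiplies volume by a constant. The new plug $P_k$ rotates $\{k/N\leq y\leq(k+1)/N\}$ by $\alpha$, and in case (1) it has a reservoir of flux $w/N$. It is embedded as above by means of the functions
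$$\frac{\pi(Ny-k,t)+k}N\qquad\text{and}\qquad\frac{S(Ny-k,t)}N,$$
so it is $\eta$-thin for large $N$. As $\delta<1/6$, the plugs $P_k$ with $k$ even are supported over disjoint intervals of $y$. They therefore combine into one $\eta$-thin plug of length $6$. The same holds for $k$ odd, and we place these two plugs one after the other.
\end{proof}
\end{lemma}

Let $M\subset W$ be as in Theorem \ref{thm:ham}, with the induced metric and a volume form $\mu$. The equation $\iota_X\mu=\Omega|_M$ defines a nonsingular exact field $X$ whose orbits are the characteristics.

Consider a flow box $\Sigma\times[0,\ell]$ of $X$, and extend the function $t$ to a neighborhood of its closure in $W$. The vector field $v_t$ defined by $\iota_{v_t}\Omega=dt$ is transverse to $M$, because $dt(X)\neq0$. For some $\eta>0$, its flow gives a symplectic embedding of $(\Sigma\times[0,\ell]\times(-\eta,\eta),\nu+ds\wedge dt)$ into $W$ whose image meets $M$ only along $s=0$. So the insertion of an $\eta$-thin plug is realized by an isotopy of $M$ inside this image: the new embedding pulls $\Omega$ back to $\omega_{X'}$, where $X'$ is the new field.

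Now repeat Section \ref{section:proof} with the plugs of Lemma \ref{lemma:thin}. There are finitely many boxes, since $M$ is compact. The plugs have length $12$ in Lemma \ref{lemma:triples} and $48$ in Proposition \ref{prop:small}. These lengths do not depend on $\eta$, so we may choose $\eta$ after the boxes, small enough for the thickened boxes to be disjoint. Using several reservoirs for a triangle makes no difference, as we color each of them in the same way.

The first round of insertions gives an embedding $e_1$ with $e_1^*\Omega=\omega_{X_1}$. The second round, performed on the hypersurface $e_1(M)$, gives an embedding $e_2$ with $e_2^*\Omega=\omega_Y$. Each round moves points only inside slightly thickened boxes. Thus $e_1$ can be taken $3\eps$-close to the inclusion. The images under $e_1$ of the boxes of the second round then have diameter less than $15\eps$, so $e_2$ can be taken $20\eps$-close to the inclusion. The characteristics of $e_2(M)$ are the images of the orbits of $Y$, and have diameter at most $21\eps+40\eps$. Since $\eps$ is arbitrary, Theorem \ref{thm:ham} follows.

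\begin{rem}
Our plugs use cutoff functions, and we do not know whether the field in Theorem \ref{thm:euclid} can be real analytic, as the dissipative examples of \cite{KK96} are. We also leave open Theorem \ref{thm:ham} in higher dimensions. There the sections carry a symplectic form, and bricks of equal volume need not be symplectomorphic.
\end{rem}

\begin{thebibliography}{Mau81}

\bibitem[Cie97]{Cie97} K.~Cieliebak, \emph{Symplectic boundaries: creating and destroying closed characteristics}, Geom. Funct. Anal. \textbf{7} (1997), 269--321.

\bibitem[EM02]{EM02} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[For17]{For17} J.~Ford, \emph{Measure-preserving dynamical systems on $\R^3$ with all trajectories bounded}, Ph.D. thesis, Auburn University, 2017.

\bibitem[Gin95]{Gin95} V.~L.~Ginzburg, \emph{An embedding $S^{2n-1}\to\R^{2n}$, $2n-1\geq7$, whose Hamiltonian flow has no periodic trajectories}, Internat. Math. Res. Notices (1995), no.~2, 83--97.

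\bibitem[Gro86]{Gro86} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[HS26]{HS26} \emph{A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four}, preprint, arXiv:2612.39742, 2026.

\bibitem[Ill78]{Ill78} S.~Illman, \emph{Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group}, Math. Ann. \textbf{233} (1978), 199--220.

\bibitem[JY69]{JY69} G.~S.~Jones and J.~A.~Yorke, \emph{The existence and nonexistence of critical points in bounded flows}, J. Differential Equations \textbf{6} (1969), 238--246.

\bibitem[Kno57]{Kno57} H.~Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. \textbf{4} (1957), 39--52.

\bibitem[Kup96]{Kup96} G.~Kuperberg, \emph{A volume-preserving counterexample to the Seifert conjecture}, Comment. Math. Helv. \textbf{71} (1996), 70--97.

\bibitem[KK96]{KK96} G.~Kuperberg and K.~Kuperberg, \emph{Generalized counterexamples to the Seifert conjecture}, Ann. of Math. \textbf{144} (1996), 239--268.

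\bibitem[KR81]{KR81} K.~Kuperberg and C.~Reed, \emph{A rest point free dynamical system on $\R^3$ with uniformly bounded trajectories}, Fund. Math. \textbf{114} (1981), 229--234.

\bibitem[KR89]{KR89} K.~Kuperberg and C.~Reed, \emph{A dynamical system on $\R^3$ with uniformly bounded trajectories and no compact trajectories}, Proc. Amer. Math. Soc. \textbf{106} (1989), 1095--1097.

\bibitem[Lem21]{Lem21} J.~Lema, \emph{Uniform foliations with Reeb components}, arXiv:2112.04053, 2021.

\bibitem[Mau81]{Mau81} R.~D.~Mauldin (ed.), \emph{The Scottish Book}, Birkh\"auser, 1981.

\bibitem[Sch57]{Sch57} S.~Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. \textbf{66} (1957), 270--284.

\bibitem[Ver84]{Ver84} A.~Verona, \emph{Stratified mappings: structure and triangulability}, Lecture Notes in Math. 1102, Springer, 1984.

\bibitem[Wil66]{Wil66} F.~W.~Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. \textbf{84} (1966), 529--536.

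\end{thebibliography}

\end{document}
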